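\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Isoc}{\operatorname{Isoc}}
\newcommand{\FIsoc}{F\textrm{-}\!\operatorname{Isoc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\wdh}[1]{\widehat{#1}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
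\numberwithin{equation}{section}

\title[A Koecher principle]{A Koecher principle for convergent isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that overconvergence of an isocrystal on a smooth variety in characteristic $p$ can be tested away from codimension three in any partial compactification, however singular. With a Frobenius structure, codimension two suffices. We also prove that rigid and convergent cohomology agree in a range given by the codimension of the boundary. In particular, every convergent isocrystal on a Siegel modular variety of genus $g\geq 3$ is overconvergent, and so is every convergent $F$-isocrystal for $g\geq 2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth variety $U$ over a perfect field $k$ of characteristic $p$ carries two kinds of $p$-adic local systems.

The \emph{convergent} isocrystals form a category $\Isoc(U)$. They are what one obtains from $p$-divisible groups and from $p$-adic representations of $\pi_1(U)$. The \emph{overconvergent} isocrystals form a category $\Isoc^{\dagger}(U)$, and satisfy in addition a growth condition at infinity. See \cite{Ber96} and \cite{LS07} for the definitions. Overconvergent $F$-isocrystals have finite-dimensional cohomology \cite{Ked06}, hence rational $L$-functions when $k$ is finite. Convergent ones behave much worse. The convergent cohomology of the affine line is infinite-dimensional, and the $L$-function of a convergent $F$-isocrystal need not be meromorphic \cite{Wan96}.

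The two notions agree when $U$ is proper. Many moduli spaces are not proper, but have a singular compactification whose boundary has codimension at least two. On a Shimura variety of this kind, the growth condition at the cusps is automatic for modular forms. This is the \emph{Koecher principle}; see \cite{BB66}, and \cite{Lan16} for higher coherent cohomology. We show that the growth condition is automatic for isocrystals as well.

\subsubsection{}
Our main result is local. For an open immersion $U\subset X$, let $\Isoc(U,X)$ be the category of isocrystals on $U$ that are overconvergent along $X\setminus U$, and let $H^i(U,X;E)$ be the cohomology of an object $E$. The case $X=U$ gives $\Isoc(U)$ and $H^i_{\conv}$. The case of a proper $X$ gives $\Isoc^{\dagger}(U)$ and $H^i_{\rig}$.

\begin{theorem}[Propositions \ref{prop: cohomology} and \ref{prop: extension}]\label{thm: main}
Let $X$ be an irreducible variety over $k$, let $U\subset X$ be a nonempty smooth open subset, and let $Z\subset X\setminus U$ be closed of codimension at least $c\geq 2$ in $X$.
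\begin{enumerate}
\item If $c\geq 3$, then $\Isoc(U,X)\to\Isoc(U,X\setminus Z)$ is an equivalence.
\item The functor $\FIsoc(U,X)\to\FIsoc(U,X\setminus Z)$ is an equivalence.
\item For every $E\in\Isoc(U,X)$, the map
\[ H^i(U,X;E)\to H^i(U,X\setminus Z;E) \]
is bijective for $i\leq c-2$ and injective for $i=c-1$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the singularities of $X$ or of $X\setminus U$, and $X$ need not lift to characteristic zero.

The closest earlier result is Shiho's purity theorem \cite{Shi11}. It gives (2) when $X$ is smooth and $X\setminus U$ is a simple normal crossings divisor. It needs a Frobenius structure, and its hypotheses exclude minimal compactifications. Kedlaya's purity theorem \cite[Proposition 5.3.3]{Ked07} needs no Frobenius structure, but it extends an isocrystal across a subset of a smooth variety along which overconvergence is already assumed. His full faithfulness theorem \cite{Ked04} concerns morphisms rather than objects. To our knowledge, (2) was not known for singular $X$, and (1) and (3) are new in this generality.

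\subsubsection{}
Taking for $X$ a minimal compactification and for $Z$ its boundary, we obtain the following.

\begin{theorem}[Theorem \ref{thm: shimura}]\label{thm: shimura intro}
Let $S$ be the special fiber of a Hodge-type Shimura variety of neat level, hyperspecial at $p$. Suppose that the boundary of the Baily--Borel compactification has codimension at least $c\geq 2$. Then $\FIsoc^{\dagger}(S)\simeq\FIsoc(S)$, and rigid and convergent cohomology of $S$ agree in degrees at most $c-2$. If $c\geq 3$, then $\Isoc^{\dagger}(S)\simeq\Isoc(S)$.
\end{theorem}

For the Siegel variety of genus $g$ one has $c=g$. The statement on $F$-isocrystals also holds for moduli of curves of genus at least three (Corollary \ref{cor: curves}). On all these varieties the Dieudonn\'e isocrystal of an arbitrary $p$-divisible group is overconvergent, and over a finite field every convergent $F$-isocrystal has a rational $L$-function (Corollary \ref{cor: monodromy}).

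\subsubsection{}
The proof has two steps. We first reduce to the pair $(\mathbb{G}_m\times\A^{d-1},\A^d)$ by pushing forward along a finite map that is \'etale outside one hyperplane. Such maps go back to Abhyankar for curves and to Kedlaya \cite{Ked05} in general. Their use to simplify questions on isocrystals is also due to Kedlaya \cite{Ked06}. Here they remove the singularities of $X$ while preserving the codimension of $Z$.

For this pair, (2) is a case of Shiho's theorem, which we quote. Parts (1) and (3) are proved directly and do not depend on that theorem. The main point is Lemma \ref{lem: factorization}, a variant of Cartan's lemma with a parameter. It shows that a suitably normalized trivialization on the boundary of an annulus solves a linear fixed point equation, and therefore extends into the annulus. Codimension three plays the same role as in Grothendieck's algebraization theorems \cite{SGA2} and in the extension theory of coherent analytic sheaves \cite{ST71}.

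We do not treat isocrystals without Frobenius structure when $c=2$, beyond full faithfulness. See subsection \ref{subsec: bounds} for the other bounds.

\section{Isocrystals on pairs}\label{sec: pairs}

In subsection \ref{subsec: set up} we list the standard facts that we use. In subsection \ref{subsec: finite maps} we construct the finite maps needed for the reduction.

\subsection{Set up}\label{subsec: set up}

Let $W=W(k)$ and $K=W[1/p]$. All isocrystals have coefficients in $K$. An $F$-isocrystal is an isocrystal $E$ with an isomorphism $F^*E\cong E$. A variety is a reduced separated $k$-scheme of finite type. Radii $\lambda$ always lie in $p^{\Q}\cap(0,1]$.

\begin{definition}
A \emph{pair} $(U,X)$ consists of an irreducible variety $X$ and a nonempty smooth open subset $U$. A \emph{cover} of $(U,X)$ is a finite family of pairs of one of the following forms:
\begin{enumerate}
\item $(U\cap X_\alpha,X_\alpha)$, where the $X_\alpha$ form an open cover of $X$;
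\item $(U_\alpha,X)$, where the $U_\alpha$ form an open cover of $U$.
\end{enumerate}
A \emph{$c$-triple} $(U,X,Z)$ is a pair together with a closed subset $Z\subset X\setminus U$ of codimension at least $c$ in $X$.
\end{definition}

The following facts are due to Berthelot; see \cite[\S\S 2.1--2.3]{Ber96} and \cite[Chapters 4--8]{LS07}.

\begin{proposition}\label{prop: standard}\leavevmode
\begin{enumerate}
\item The category $\Isoc(U,X)$ is abelian and has tensor products and duals. One has $\operatorname{Hom}(E,E')=H^0(U,X;E^\vee\otimes E')$.
\item Objects and morphisms glue along covers. The complex $R\Gamma(U,X;E)$ is computed by the \v{C}ech complex of any cover.
\item Let $\pi:(U,X)\to(U',X')$ be a map of pairs such that $X\to X'$ is proper and $U=\pi^{-1}(U')\to U'$ is an isomorphism. Then $\pi^*$ is an equivalence and preserves cohomology.
\item Let $\mathcal{A}$ be a flat $p$-adically complete $W$-algebra with $X=\Spec\mathcal{A}/p$. Suppose that $U=\{t\neq0\}$ for some $t\in\mathcal{A}$, and that $t_1,\dots,t_d\in\mathcal{A}$ give \'etale coordinates on $U$. Let $\mathcal{A}_\lambda$ be the affinoid algebra of the locus $|t|\geq\lambda$ in the generic fiber, and put $\mathcal{A}^\dagger=\varinjlim_{\lambda<1}\mathcal{A}_\lambda$. Then $\Isoc(U,X)$ is the category of finite projective $\mathcal{A}^\dagger$-modules $M=\varinjlim M_\lambda$ with an integrable connection satisfying the following condition: for each $\eta<1$, for all $\lambda<1$ close enough to $1$, and for all $m\in M_\lambda$,
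\begin{equation}\label{eq: convergence}
\bigl|\partial^{\,\nu}m/\nu!\bigr|_\lambda\,\eta^{|\nu|}\longrightarrow0\qquad(|\nu|\to\infty).
\end{equation}
The complex $R\Gamma(U,X;M)$ is the de Rham complex of $M$.
\end{enumerate}
\end{proposition}

We need Shiho's theorem only for $(U,X)=(\mathbb{G}_m\times\A^{d-1},\A^d)$.

\begin{theorem}[{\cite[Theorem 3.1]{Shi11}}]\label{thm: shiho}
Let $(U,X,Z)$ be a $2$-triple such that $X$ is smooth and $X\setminus U$ is a simple normal crossings divisor. Then $\FIsoc(U,X)\to\FIsoc(U,X\setminus Z)$ is an equivalence.
\end{theorem}

\subsection{Finite maps to affine space}\label{subsec: finite maps}

Fix $d\geq1$ and put
\[ X_0=\Spec k[t_1,\dots,t_d],\qquad t=t_1,\qquad H=\{t=0\},\qquad U_0=X_0\setminus H. \]
The next lemma is an affine variant of the main theorem of \cite{Ked05}. We include a proof, since we need the boundary to stay at finite distance.

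\begin{lemma}\label{lem: finite map}
Let $(U,X)$ be a pair with $X=\Spec A$ of dimension $d$, and let $u\in U$ be a closed point. There is a finite surjection $f:X\to X_0$, \'etale over $U_0$, such that $u\in f^{-1}(U_0)\subset U$.
\end{lemma}

\begin{proof}
After shrinking $U$ around $u$, choose $y_1,\dots,y_d\in A$ whose differentials form a basis of $\Omega^1_U$. Replacing $y_1$ by $y_1+1$ if necessary, we may assume that $y_1(u)\neq0$.

Let $\overline{X}$ be the projective closure of $X$ for some affine embedding. Let $S$ be its homogeneous coordinate ring, and let $z\in S_1$ define $X_\infty=\overline{X}\setminus X$, so that $A=S/(z-1)$. The set $X_\infty$ has pure dimension $d-1$. Hence the closure of $X\setminus U$ contains no component of $X_\infty$. By homogeneous prime avoidance, there is a form $\alpha\in S$ which vanishes on $X\setminus U$, but not at $u$ and not on any component of $X_\infty$. In the same way, choose successively forms $\sigma_1,\dots,\sigma_d$ of positive degree, vanishing at $u$, such that each term of the sequence
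\[ \alpha\sigma_1,\ \sigma_2,\ \dots,\ \sigma_d \]
lowers the dimension of the common zero set in $X_\infty$. These $d$ forms then have no common zero in $X_\infty$. Replacing $\sigma_i$ by a power, we may assume that $y_i$ is the image of a form of degree less than $p\deg\sigma_i$.

Let $a,s_i\in A$ be the images of $\alpha,\sigma_i$. Define $f$ by
\[ t_1=a^p(y_1+s_1^p),\qquad t_i=y_i+s_i^p\quad(i\geq2). \]
The $t_i$ are the images of forms $T_i$ with $T_1\equiv(\alpha\sigma_1)^p$ and $T_i\equiv\sigma_i^p$ modulo $z$ for $i\geq2$. So $z,T_1,\dots,T_d$ have no common zero on $\overline{X}$, and $S$ is finite over the subring that they generate. Setting $z=1$, we see that $f$ is finite. It is surjective because $\dim X=d$.

We have $t_1(u)=a(u)^py_1(u)\neq0$. The locus $t_1\neq0$ is contained in $\{a\neq0\}\subset U$. There the forms $dt_1=a^pdy_1$ and $dt_i=dy_i$, $i\geq2$, are a basis of $\Omega^1$, so $f$ is \'etale.
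\end{proof}

\begin{lemma}\label{lem: chart}
In the setting of Lemma \ref{lem: finite map}, there are finite surjections
\[ X\xrightarrow{\ \pi\ }Y\xrightarrow{\ f\ }X_0 \]
with the following properties.
\begin{enumerate}
\item The open set $V=(f\pi)^{-1}(U_0)$ satisfies $u\in V\subset U$.
\item The map $V\to f^{-1}(U_0)$ is an isomorphism, and $f$ is \'etale over $U_0$.
\item The map $f$ lifts to a finite flat $W\langle t_1,\dots,t_d\rangle$-algebra $\mathcal{B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_1:X\to X_0$ be given by Lemma \ref{lem: finite map}. Choose $y\in A$ such that $y(u)$ is a nonzero generator of $k(u)$ over $k$, and such that $y$ vanishes at the other points of $f_1^{-1}(f_1(u))$. Let $Y\subset\A^{d+1}$ be the image of $\pi=(f_1,y)$. It is an integral hypersurface. The point $u$ is the only point over $\pi(u)$, the map $\pi$ is unramified at $u$, and the residue field extension is trivial. By Nakayama's lemma, $\pi$ is an isomorphism over a neighborhood $U'$ of $\pi(u)$. We may assume that $\pi^{-1}(U')\subset U$.

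Apply Lemma \ref{lem: finite map} to $(U',Y)$ and $\pi(u)$ to obtain $f$. Then (1) and (2) hold, and $f$ is flat because $Y$ is Cohen--Macaulay. Lift the equation of $Y$ to obtain a flat $p$-adically complete $W$-algebra $\mathcal{B}$, and lift the $t_i$ to $\mathcal{B}$. The resulting map $W\langle t_1,\dots,t_d\rangle\to\mathcal{B}$ is finite and flat, since it is so modulo $p$.
\end{proof}

The following is a special case of Tsuzuki's finite \'etale direct image \cite[\S 5.1]{Tsu02}.

\begin{lemma}\label{lem: pushforward}
Let $\phi=f\pi$ be as in Lemma \ref{lem: chart}. For each closed subset $Z_0\subset H$ there is a functor
\[ \phi_*:\Isoc\bigl(V,X\setminus\phi^{-1}(Z_0)\bigr)\to\Isoc(U_0,X_0\setminus Z_0). \]
It is compatible with enlarging $Z_0$, and it preserves $R\Gamma$. Every $E$ is a direct summand of $\phi^*\phi_*E$. The same holds for $F$-isocrystals.
\end{lemma}

\begin{proof}
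By Proposition \ref{prop: standard}(3) we may replace $X$ by $Y$. Over a principal open subset of $X_0$, apply Proposition \ref{prop: standard}(4) on both sides, with the same $t$ and the same coordinates $t_i$. The map between the rings of overconvergent functions is finite flat. It is \'etale on $|t|=1$, hence on $|t|\geq\lambda$ for $\lambda$ close to $1$.

The functor $\phi_*$ is restriction of scalars along this map. It changes neither \eqref{eq: convergence} nor the de Rham complex, and these local descriptions glue. The diagonal idempotent is horizontal, and it gives a natural section of $\phi^*\phi_*E\to E$. Finally, $\phi_*$ and this section commute with $F^*$, because the relative Frobenius of the \'etale map $V\to U_0$ is an isomorphism.
\end{proof}

\section{Extension along a hyperplane}\label{sec: hyperplane}

In this section we treat the pair $(U_0,X_0)$. Fix $c\geq2$ and a closed subset $Z\subset H$ of codimension at least $c$ in $X_0$, hence at least $c-1$ in $H$.

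In subsection \ref{subsec: laurent} we introduce the spaces of Laurent series. In subsection \ref{subsec: homotopy} we turn the hypothesis on $Z$ into a bounded homotopy, and in subsection \ref{subsec: factorization} we use the homotopy to factor matrices. The conclusions are collected in subsection \ref{subsec: summary}.

\subsection{Laurent series}\label{subsec: laurent}

For a Banach space $B$ over $K$, let $B_{[\lambda]}$ be the Banach space of series $b=\sum_{n\in\Z}b_nt^n$ with $b_n\in B$ and $|b_n|\max(1,\lambda^n)\to0$ as $|n|\to\infty$. Its norm is
\[ |b|_\lambda=\max_n|b_n|\max(1,\lambda^n). \]
Put $\wdh{B}=B_{[1]}$ and $B^\dagger=\bigcup_{\lambda<1}B_{[\lambda]}\subset\wdh{B}$. A bounded linear map $B\to B'$ acts coefficientwise on all these spaces, with the same bound. Matrices and finite direct sums carry the maximum norm.

\begin{lemma}\label{lem: laurent}\leavevmode
\begin{enumerate}
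\item The subspace $B^\dagger$ is dense in $\wdh{B}$. For $b\in B^\dagger$ we have $|b|_\lambda\to|b|_1$ as $\lambda\to1$.
\item If $B\subset B'$ is isometric, then $\wdh{B}\cap B'^{\dagger}=B^\dagger$.
\item Let $B$ be a Banach algebra. A square matrix $u$ over $B^\dagger$ with $|u-1|_1<1$ is invertible over $B^\dagger$. A finite $B^\dagger$-module $N$ with $N\otimes\wdh{B}=0$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Laurent polynomials are dense in every $B_{[\lambda]}$, and the norm of a Laurent polynomial is continuous in $\lambda$. This gives (1). Part (2) is clear from the definitions.

In (3), we have $|u-1|_\lambda<1$ for $\lambda$ close to $1$, so the geometric series converges over $B_{[\lambda]}$. If $N\neq0$, then $N$ has a quotient $B^\dagger/\mathfrak{m}$ with $\mathfrak{m}$ maximal, and $\mathfrak{m}\wdh{B}=\wdh{B}$. By density, $\mathfrak{m}$ contains an element $u$ with $|u-1|_1<1$. This element is a unit, which is a contradiction.
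\end{proof}

\subsection{A bounded homotopy}\label{subsec: homotopy}

Choose $g_1,\dots,g_m\in W[t_2,\dots,t_d]$ whose reductions are nonzero and have $Z$ as their common zero set in $H$. For $I\subset\{1,\dots,m\}$ put $g_I=\prod_{i\in I}g_i$ and
\[ R_I^\circ=W\langle t_2,\dots,t_d,g_I^{-1}\rangle,\qquad R_I=R_I^\circ[1/p],\qquad R=R_\emptyset. \]
Give $R_I$ the $p$-adic norm with unit ball $R_I^\circ$. The maps $R_I\to R_J$ for $I\subset J$ are isometric, since they are injective modulo $p$. Let
\[ C^q=\bigoplus_{|I|=q+1}R_I\qquad(q\geq-1) \]
be the augmented \v{C}ech complex, with differential $\delta$. Thus $C^{-1}=R$.

\begin{lemma}\label{lem: homotopy}
There are $K$-linear maps $h:C^q\to C^{q-1}$ of norm at most $1$, for $q\leq c-2$, such that
\[ h\delta+\delta h=1\quad\text{on }C^q\text{ for }q\leq c-3. \]
\end{lemma}

\begin{proof}
Reduce the unit balls modulo $p$. The resulting complex has the local cohomology $H^{q+1}_Z(H,\OO_H)$ as its cohomology in degree $q$. As $H$ is smooth and $Z$ has codimension at least $c-1$ in $H$, this group vanishes for $q\leq c-3$. So a $k$-linear homotopy exists modulo $p$ in the stated range.

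Each unit ball is the $p$-adic completion of a free $W$-module. Hence the homotopy lifts to $W$-linear maps $h'$. In degrees $q\leq c-3$, the operator $\theta=h'\delta+\delta h'$ is congruent to $1$ modulo $p$, so it is an isometric automorphism. It commutes with $\delta$ in these degrees. We take $h=\theta^{-1}h'$.
\end{proof}

The maps $h$ act coefficientwise in $t$. So the same identity holds on $C^q_{[\lambda]}$ for every $\lambda$, and $h$ has norm at most $1$ at every radius.

\subsection{Factorization of matrices}\label{subsec: factorization}

\begin{lemma}\label{lem: factorization}
Assume $c\geq3$. For $1\leq i\leq m$, let $u_i\in\GL_r(\wdh{R}_i)$ satisfy $|u_i-1|_1<1$. Suppose that
\[ \gamma_{ij}:=u_i^{-1}u_j\in\GL_r(R_{ij}^\dagger)\qquad(i<j). \]
Then there is $w\in\GL_r(\wdh{R})$ such that $wu_i\in\GL_r(R_i^\dagger)$ for all $i$.
\end{lemma}

\begin{proof}
Apply $h$ and $\delta$ to matrices entrywise. Since $c\geq3$, Lemma \ref{lem: homotopy} gives $h\delta=1$ on $\wdh{R}$, and $h\delta+\delta h=1$ on $\wdh{C}^0$.

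By the first identity, the $K$-linear operator $w\mapsto h\bigl((wu_i)_i\bigr)$ on $M_r(\wdh{R})$ differs from the identity by an operator of norm less than $1$. So there is a unique $w$ with
\[ h(v)=1,\qquad\text{where }v=(wu_i)_i\in M_r(\wdh{C}^0). \]
It satisfies $|w-1|_1<1$. Hence $w$ is invertible and $|v_i-1|_1<1$ for all $i$.

Define a linear operator $T$ from $0$-cochains to $1$-cochains by
\[ (Tx)_{ij}=x_i(\gamma_{ij}-1). \]
Since $v_j=v_i\gamma_{ij}$, we have $\delta v=Tv$. The second identity now gives
\begin{equation}\label{eq: fixed point}
v=\delta hv+h\delta v=\mathbf{1}+hTv,
\end{equation}
where $\mathbf{1}$ is the cochain all of whose components are the identity matrix. As $|\gamma_{ij}-1|_1<1$, the operator $hT$ has norm less than $1$ on $M_r(\wdh{C}^0)$. So \eqref{eq: fixed point} forces
\[ v=\sum_{n\geq0}(hT)^n\mathbf{1}. \]

By Lemma \ref{lem: laurent}(1), there is $\lambda<1$ with $|\gamma_{ij}-1|_\lambda<1$ for all $i<j$. Then $hT$ also has norm less than $1$ on $M_r(C^0_{[\lambda]})$, and the same series converges there. Thus each $v_i$ has entries in $R_i^\dagger$. It is invertible by Lemma \ref{lem: laurent}(3).
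\end{proof}

\subsection{Summary}\label{subsec: summary}

The variety $X_0\setminus Z$ is covered by $U_0$ and the open sets $\{g_i\neq0\}$. In Proposition \ref{prop: standard}(4), the ring attached to $\{g_I\neq0\}$ is $R_I^\dagger$, and the ring attached to $U_0\cap\{g_I\neq0\}$ is $\wdh{R}_I$. So an object of $\Isoc(U_0,X_0)$ is a module with connection over $R^\dagger$. An object of $\Isoc(U_0,X_0\setminus Z)$ consists of modules with connection $\wdh{M}$ over $\wdh{R}$ and $M_I$ over $R_I^\dagger$, for $I\neq\emptyset$, together with compatible horizontal isomorphisms
\begin{equation}\label{eq: gluing}
M_I\otimes R_J^\dagger\cong M_J\quad(I\subset J),\qquad M_I\otimes\wdh{R}_I\cong\wdh{M}\otimes\wdh{R}_I.
\end{equation}
All these modules are finite projective and satisfy \eqref{eq: convergence}.

For a $c$-triple $(U,X,Z)$ and $E\in\Isoc(U,X)$, we write
\[ \mathcal{K}(U,X,Z;E)=\Cone\bigl(R\Gamma(U,X;E)\to R\Gamma(U,X\setminus Z;E)\bigr). \]

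\begin{proposition}\label{prop: model}\leavevmode
\begin{enumerate}
\item For $M\in\Isoc(U_0,X_0)$, the complex $\mathcal{K}(U_0,X_0,Z;M)$ has no cohomology in degrees $\leq c-2$. In particular, $\Isoc(U_0,X_0)\to\Isoc(U_0,X_0\setminus Z)$ is fully faithful.
\item If $c\geq3$, this functor is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $D^\bullet$ be the \v{C}ech complex formed by the rings of the above cover, augmented by $R^\dagger$ in degree $-1$. Then $D^q=(C^q)^\dagger\oplus\wdh{C}^{q-1}$, and $D^\bullet$ is the mapping fiber of the inclusion $(C^\bullet)^\dagger\to\wdh{C}^\bullet$. It is therefore quasi-isomorphic to $\bigl(\wdh{C}^\bullet/(C^\bullet)^\dagger\bigr)[-1]$. The homotopy of Lemma \ref{lem: homotopy} acts on this quotient. Hence $D^\bullet$ is exact in degrees $\leq c-2$.

The same holds for $D^\bullet\otimes_{R^\dagger}(M\otimes\Omega^j)$, because $M\otimes\Omega^j$ is projective. These complexes, for $j\geq0$, are the rows of a double complex with total complex $\mathcal{K}(U_0,X_0,Z;M)$. This proves the vanishing. As $c\geq2$, restriction is bijective on $H^0$, and full faithfulness follows from Proposition \ref{prop: standard}(1).

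(2) Let $(\wdh{M},M_I)$ be an object of the target. We first reduce to the case where $\wdh{M}$ is free. We have $\wdh{R}=\mathcal{R}[1/p]$ with $\mathcal{R}=W\langle t^{\pm1},t_2,\dots,t_d\rangle$. This ring is regular, so $K_0(\mathcal{R})\to K_0(\wdh{R})$ is surjective. Moreover, $K_0(\mathcal{R})=K_0(\mathcal{R}/p)=\Z$. Thus $\wdh{M}$ is stably free. By (1), the essential image of our functor is closed under direct summands. So we may add a trivial isocrystal, and assume that $\wdh{M}$ has a basis $e$, written as a row of length $r$.

The module $M_i$ is dense in $M_i\otimes\wdh{R}_i=\wdh{M}\otimes\wdh{R}_i$. Choose a row $e_i$ of elements of $M_i$ such that $e_i=eu_i$ with $|u_i-1|_1<1$. By Lemma \ref{lem: laurent}(3), $e_i$ generates $M_i$. As $M_i$ is projective of rank $r$, it is a basis. Both $e_i$ and $e_j$ are then bases of $M_{ij}$, so $u_i^{-1}u_j\in\GL_r(R_{ij}^\dagger)$.

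Let $w$ be given by Lemma \ref{lem: factorization}. Then
\[ e'=ew^{-1}=e_i(wu_i)^{-1} \]
is a basis of $\wdh{M}$ and of every $M_I$, compatibly with \eqref{eq: gluing}. In this basis the connection matrices have entries in $\wdh{R}\cap R_1^\dagger$, which is $R^\dagger$ by Lemma \ref{lem: laurent}(2). They define an integrable connection on the free $R^\dagger$-module $M$ with basis $e'$.

The inclusion $R_{[\lambda]}\subset(R_1)_{[\lambda]}$ is isometric for every $\lambda$. So $M$ satisfies \eqref{eq: convergence} because $M_1$ does. Thus $M$ lies in $\Isoc(U_0,X_0)$, and it restricts to the given object.
\end{proof}

\section{General pairs}\label{sec: general}

We now prove Theorem \ref{thm: main}. Subsection \ref{subsec: cohomology} treats cohomology, and with it full faithfulness. Subsection \ref{subsec: extension} uses full faithfulness to glue the extensions supplied by Section \ref{sec: hyperplane}. Throughout, $c\geq2$ is fixed.

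Call a $c$-triple $(V,X,Z)$ \emph{small} if $X$ is affine and $V=\phi^{-1}(U_0)$ for a map $\phi=f\pi$ as in Lemma \ref{lem: chart}. In this case we put
\begin{equation}\label{eq: saturation}
Z_0=\phi(Z)\subset H,\qquad Z'=\phi^{-1}(Z_0)\supset Z.
\end{equation}
Since $\phi$ is finite and surjective, $Z_0$ and $Z'$ have the same dimension as $Z$. So $(U_0,X_0,Z_0)$, $(V,X,Z')$ and $(V,X\setminus Z,Z'\setminus Z)$ are $c$-triples.

We may ignore triples with $Z=\emptyset$. By Lemma \ref{lem: chart}, any other $c$-triple becomes small after passing to a cover of the first kind, and then to a cover of the second kind.

\subsection{Comparison of cohomology}\label{subsec: cohomology}

\begin{proposition}\label{prop: cohomology}
Let $(U,X,Z)$ be a $c$-triple and let $E\in\Isoc(U,X)$. Then
\[ H^i\mathcal{K}(U,X,Z;E)=0\qquad(i\leq c-2). \]
Consequently, Theorem \ref{thm: main}(3) holds, and restriction from $(U,X)$ to $(U,X\setminus Z)$ is fully faithful on isocrystals and on $F$-isocrystals.
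\end{proposition}

\begin{proof}
We use induction on $i$, for all $c$-triples and all $E$ at once. The assertion is trivial for $i<-1$. Let $i\leq c-2$, and suppose that it holds in all smaller degrees.

By the \v{C}ech spectral sequence and the induction hypothesis, $H^i\mathcal{K}$ injects into the product of the corresponding groups for the members of any cover. So it suffices to treat a small triple $(V,X,Z)$. With the notation \eqref{eq: saturation}, the two successive restrictions from $X$ to $X\setminus Z$ and to $X\setminus Z'$ give an exact sequence
\[ H^{i-1}\mathcal{K}(V,X\setminus Z,Z'\setminus Z;E)\to H^i\mathcal{K}(V,X,Z;E)\to H^i\mathcal{K}(V,X,Z';E). \]
The left term vanishes by induction. By Lemma \ref{lem: pushforward}, the right term is $H^i\mathcal{K}(U_0,X_0,Z_0;\phi_*E)$, which vanishes by Proposition \ref{prop: model}(1).

The long exact sequence of the cone now gives Theorem \ref{thm: main}(3). Its case $i=0$ is full faithfulness for isocrystals. Compatibility of a morphism with Frobenius structures can be checked after a faithful restriction, so full faithfulness for $F$-isocrystals follows.
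\end{proof}

\subsection{Extension of isocrystals}\label{subsec: extension}

\begin{proposition}\label{prop: extension}
Let $(U,X,Z)$ be a $c$-triple. Every object of $\FIsoc(U,X\setminus Z)$ extends to $\FIsoc(U,X)$. If $c\geq3$, every object of $\Isoc(U,X\setminus Z)$ extends to $\Isoc(U,X)$.
\end{proposition}

\begin{proof}
We treat both cases together. Suppose that an object $E$ extends over each member of a cover. By Proposition \ref{prop: cohomology}, applied to the double and triple intersections, the gluing isomorphisms extend uniquely and satisfy the cocycle condition. Then $E$ extends by Proposition \ref{prop: standard}(2). So we may assume that the triple is small, say $(V,X,Z)$.

Let $E'$ be the restriction of $E$ to $(V,X\setminus Z')$. The object $\phi_*E'$ on $(U_0,X_0\setminus Z_0)$ extends to an object $N$ on $(U_0,X_0)$. For $F$-isocrystals this is Theorem \ref{thm: shiho}. For isocrystals with $c\geq3$ it is Proposition \ref{prop: model}(2).

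By Lemma \ref{lem: pushforward}, $E'$ is the image of an idempotent endomorphism of the restriction of $\phi^*N$ to $(V,X\setminus Z')$. By full faithfulness for $(V,X,Z')$, this idempotent extends to $\phi^*N$. Let $\widetilde{E}$ be its image. Then $\widetilde{E}$ and $E$ become isomorphic on $(V,X\setminus Z')$. By full faithfulness for $(V,X\setminus Z,Z'\setminus Z)$, they are isomorphic on $(V,X\setminus Z)$.
\end{proof}

This completes the proof of Theorem \ref{thm: main}. We record the case where $X$ is proper and $Z$ is the whole boundary.

\begin{corollary}\label{cor: koecher}
Let $U$ be a smooth variety. Suppose that each connected component of $U$ has a compactification whose boundary has codimension at least $c\geq2$.
\begin{enumerate}
\item The functor $\FIsoc^\dagger(U)\to\FIsoc(U)$ is an equivalence.
\item If $c\geq3$, the functor $\Isoc^\dagger(U)\to\Isoc(U)$ is an equivalence.
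\item For $E\in\Isoc^\dagger(U)$, the map $H^i_{\rig}(U,E)\to H^i_{\conv}(U,E)$ is bijective for $i\leq c-2$ and injective for $i=c-1$.
\item For $E\in\FIsoc(U)$ and $i\leq c-2$, the space $H^i_{\conv}(U,E)$ is finite-dimensional.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm: main} to each component. Part (4) follows from (1) and (3), since the rigid cohomology of an overconvergent $F$-isocrystal is finite-dimensional \cite{Ked06}.
\end{proof}

\section{Minimal compactifications and other applications}\label{sec: applications}

In subsections \ref{subsec: shimura} and \ref{subsec: curves} we check the hypothesis of Corollary \ref{cor: koecher} for Shimura varieties and for moduli of curves. Subsection \ref{subsec: monodromy} gives two consequences for monodromy and $L$-functions, and subsection \ref{subsec: bounds} discusses the bounds.

\subsection{Shimura varieties}\label{subsec: shimura}

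Consider a Shimura variety of Hodge type and neat level, with group $G$ and dimension $d$. Suppose that the boundary of its Baily--Borel compactification has codimension at least $c$. One can take $c\geq2$ unless $G^{\mathrm{ad}}$ has a factor $\mathrm{PGL}_{2,\Q}$; see \cite{BB66}. One can take $c=g$ for the Siegel variety of genus $g$, and $c=[F:\Q]$ for the Hilbert modular variety of a totally real field $F$.

Let $\mathscr{S}$ be the integral model at a place over $p$ obtained by normalizing a Siegel moduli scheme, and let $S$ be its special fiber. If the level is hyperspecial at $p$, then $S$ is smooth \cite{Kis10,KMP16}. By \cite[Theorem 5.2.11]{MP19}, $\mathscr{S}$ is open in a projective scheme $\mathscr{S}^{\min}$ extending the Baily--Borel compactification, and the boundary has a finite stratification by subschemes that are flat over the base.

\begin{theorem}\label{thm: shimura}
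Assume $c\geq2$.
\begin{enumerate}
\item If the level is hyperspecial at $p$, all the conclusions of Corollary \ref{cor: koecher} hold for $S$.
\item At any level, a convergent $F$-isocrystal on $S$ restricts to an overconvergent one on the smooth locus of $S_{\mathrm{red}}$. If $c\geq3$, the same holds for every convergent isocrystal on $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
By flatness, $S$ has pure dimension $d$, and the special fiber of the boundary has dimension at most $d-c$. Let $U$ be a connected component of the smooth locus of $S_{\mathrm{red}}$. Let $X$ be its closure in $\mathscr{S}^{\min}$, and put $Z=X\setminus S$. Then $X$ is projective and $(U,X,Z)$ is a $c$-triple.

If $S$ is smooth, then $Z=X\setminus U$, and Corollary \ref{cor: koecher} applies. In general, a convergent isocrystal on $S$ pulls back to an object of $\Isoc(U,X\setminus Z)$, and Theorem \ref{thm: main} applies.
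\end{proof}

\subsection{Moduli of curves}\label{subsec: curves}

\begin{corollary}\label{cor: curves}
Let $g\geq3$, and let $N\geq3$ be prime to $p$. Every convergent $F$-isocrystal on the moduli space over $k$ of smooth curves of genus $g$ with level $N$ structure is overconvergent.
\end{corollary}

\begin{proof}
The Torelli map of coarse spaces extends to a map $\overline{M}_g\to A_g^{\min}$. It sends a stable curve to the product of the Jacobians of the components of its normalization; see \cite[Chapter V]{FC90}. Let $B$ be the image of $\overline{M}_g\setminus M_g$. It has dimension $3g-5$, attained by products of Jacobians of genera $1$ and $g-1$. It is disjoint from the image of $M_g$. So $M_g\to A_g^{\min}\setminus B$ is proper, and hence finite by the Torelli theorem.

Let $U$ be a component of the moduli space with level structure, and let $X$ be the normalization, in $k(U)$, of the closure of its image in $A_g^{\min}$. Then $X$ is projective, and $U$ is the complement of the preimage of $B$. So $X\setminus U$ has codimension at least two, and Corollary \ref{cor: koecher} applies.
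\end{proof}

\subsection{Monodromy and $L$-functions}\label{subsec: monodromy}

\begin{corollary}\label{cor: monodromy}
Let $(U,X)$ be a pair such that $X\setminus U$ has codimension at least two, for example the smooth locus of a normal variety.
\begin{enumerate}
\item Let $\rho:\pi_1(U)\to\GL_n(\Q_p)$ be continuous. Let $C$ be a smooth connected curve with a map $C\to X$ whose image meets $U$. Then the pullback of $\rho$ has finite inertia at every point of $C$.
\item If $X$ is proper and $k$ is finite, the $L$-function of every convergent $F$-isocrystal on $U$ is rational. In particular this holds for the $L$-function of every $\rho$ as in (1).
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite{Cre87}, $\rho$ corresponds to a unit-root convergent $F$-isocrystal on $U$. By Theorem \ref{thm: main}(2), it is overconvergent along $X\setminus U$. Its pullback is therefore overconvergent at each point of $C$ lying over $X\setminus U$. By Tsuzuki's theorem \cite{Tsu98}, a unit-root $F$-isocrystal on a curve has finite inertia at every point where it is overconvergent. This proves (1).

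In (2), the $F$-isocrystal is overconvergent by Corollary \ref{cor: koecher}. By the trace formula of \cite{ELS93}, its $L$-function is the alternating product of the characteristic series of Frobenius on rigid cohomology with compact support. This cohomology is finite-dimensional \cite{Ked06}.
\end{proof}

\subsection{Remarks on the bounds}\label{subsec: bounds}

\begin{remark}
Theorem \ref{thm: main}(2) fails for $c=1$. The unit-root $F$-isocrystal on the ordinary locus of a modular curve has infinite inertia at the supersingular points, by Igusa's theorem. So it is not overconvergent there; see \cite{Cre87}.
\end{remark}

\begin{remark}
The range in Theorem \ref{thm: main}(3) is that of the higher Koecher principle for coherent cohomology \cite{Lan16}. We do not decide surjectivity in degree $c-1$. In degree $c$ it fails, even for constant coefficients.

Indeed, let $U$ be the complement of a rational point in $\PP^c$. The cone of $R\Gamma_{\conv}(\PP^c)\to R\Gamma_{\conv}(U)$ is the de Rham complex of the completed local cohomology module at that point, starting in degree $c-1$. In multidegree $(-n,\dots,-n)$, its lattice is the Koszul complex over $W$ on $(n,\dots,n)$. So the completed direct sum of the complexes $[W\xrightarrow{\,n\,}W]$, $n\geq1$, placed in degrees $c-1$ and $c$, is a direct summand of the lattice. Its cokernel is infinite-dimensional after inverting $p$. Hence $H^c_{\conv}(U)$ is infinite-dimensional, whereas $H^c_{\rig}(U)$ is not.
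\end{remark}

\end{document}
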